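\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}
\title{The scaling limit of non-positive planar trivalent graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of a uniformly random non-positive planar trivalent graph with $n$ boundary points, that is, of a random element of Kuperberg's web basis for $G_2$. With distances divided by $\sqrt n$, the dual surface converges to a random CAT(0) disc. This disc is flat apart from isolated cone points, and its boundary has dimension two. The graph has about $\frac{12\sqrt3}{7\pi}n\log n$ vertices. The same disc is the limit of uniform triangulations of an $n$-gon with all interior degrees at least six. There is a parallel result for $A_2$.
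\end{abstract}
\maketitle

\section{Introduction}
This paper determines what a large non-positive planar trivalent graph looks like. Such a graph is drawn in a disc, has $n$ ends on the boundary, and has at least six edges around every internal face. In the connected case its dual is a triangulation of an $n$-gon with non-positive curvature. Only $n$ is fixed. The number of vertices is free and can be of order $n^2$.

Kuperberg \cite{Ku} proved that these graphs form a basis of the invariants in the $n$-th tensor power of the seven dimensional representation of $G_2$. Westbury \cite{We} gave a bijection with lattice walks, following the bijection of Khovanov and Kuperberg \cite{KK} for $A_2$. The enumeration is now well understood. The recurrence recorded in \cite{We} is proved in \cite{BTWZ}, and Scherer \cite{Sc} found the asymptotic number of connected graphs. For $A_2$, Kogan \cite{Ko} has studied the sizes of the faces of a random graph. As far as we know, the large scale geometry had not been determined in either case.

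Our main result, Theorem \ref{main}, is that the dual surface has a scaling limit, both for the graph distance and for the polyhedral metric. Distances are of order $\sqrt n$, and the number of vertices is asymptotic in probability to
\[ \frac{12\sqrt3}{7\pi}\,n\log n . \]
Connected graphs have the same limit, up to an explicit change of scale. Theorem \ref{shape} describes the limit. It is a CAT(0) space homeomorphic to a disc. Its interior is flat except at isolated cone points, all of angle $7\pi/3$, so the only curvature that survives is that of heptagons. Its boundary has Hausdorff dimension two, and there is a closed formula for the limiting graph distance between boundary points.

For comparison, the diagrams for $A_1$ are non-crossing matchings, and their duals converge to the Brownian tree \cite{Al}. Critical random triangulations of a polygon with no condition on curvature converge to the Brownian disk, which has dimension four \cite{BM,AHS}. The limit found here is neither of these.

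The method is to read Westbury's bijection as a construction on two trees, one for each simple root. Apart from a fringe of triangles, the dual surface is a subset of the product of the trees. This description still makes sense when the walk is replaced by a Brownian excursion in the Weyl chamber. Several ingredients come from elsewhere. The subset is an analogue of Guirardel's core \cite{Gu}. The chord diagrams we use are those of Tymoczko \cite{Ty} in type $A_2$. Duals of webs are studied as CAT(0) spaces in \cite{Ku,FKK}. Pairs of correlated Brownian trees, combined in a different way, are the subject of \cite{DMS}. The passage from Littelmann paths to Brownian motion is due to Biane, Bougerol and O'Connell \cite{BBO}. Finally, we prove the distance formula from an inequality and an equality in law, as Chen and Miermont \cite{CM} do for bridges in hyperbolic space.

\section{Lattice walks}\label{walks}
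This section describes the walks and their limit. Throughout the paper $c$ denotes a positive constant, which may change from line to line.

Let $E$ be the Euclidean plane with a basis $\omega_1,\omega_2$ of lengths $1$ and $\sqrt3$ at an angle $\pi/6$. We write $y=(y_1,y_2)$ for $y_1\omega_1+y_2\omega_2$. The Weyl chamber is $C=\{y:y_1,y_2\ge0\}$. The \emph{letters} are the seven weights of the representation $V$ of dimension seven. Each is written as $H-D$, as follows.
\[
\begin{array}{c|ccccccc}
&(1,0)&(-1,1)&(2,-1)&(0,0)&(-2,1)&(1,-1)&(-1,0)\\ \hline
D&0&\omega_1&\omega_2&\omega_1&2\omega_1&\omega_2&\omega_1\\
H&\omega_1&\omega_2&2\omega_1&\omega_1&\omega_2&\omega_1&0
\end{array}
\]
The non-zero letters are unit vectors forming a regular hexagon. So a uniform letter has covariance $\sigma^2$ times the identity, where $\sigma^2=3/7$. The hexagon is the unit ball of the norm
\[ \|y\|=\max(|y_2|,\,|y_1+y_2|,\,|y_1+2y_2|). \]
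We let $N$ stand for either this \emph{hexagonal norm} or the Euclidean norm.

\begin{defn}
The \emph{path} of a word of length $n$ is the map $z:[0,n]\to E$ which starts at $0$, moves linearly by $-D$ during $[i-1,i-\frac12]$, and moves linearly by $H$ during $[i-\frac12,i]$. Here $D$ and $H$ belong to the $i$-th letter. The word is a \emph{closed walk} if $z$ stays in $C$ and $z(n)=0$.
\end{defn}

For dominant weights $\lambda,\mu$, let $w(\lambda,k,\mu)$ be the number of words of length $k$ such that $\lambda+z$ stays in $C$ and ends at $\mu$. By the tensor product rule for crystals \cite{Li,We}, this is the multiplicity of $V_\mu$ in $V_\lambda\otimes V^{\otimes k}$. Put $b_n=w(0,n,0)$.

Let $R$ be standard planar Brownian motion started at $0$ and conditioned, in the sense of Doob, to stay in $C$. The \emph{Brownian excursion in $C$} is the continuous process $e$ on $[0,1]$ whose law on $[0,t]$, for each $t<1$, has density
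\begin{equation}\label{dens}
(1-t)^{-7}\exp\bigl(-|R(t)|^2/2(1-t)\bigr)
\end{equation}
with respect to the law of $R$. It ends at $0$.

The next result is of a familiar kind, see \cite{DW}. We give a proof because the letter $(0,0)$ is forbidden on one wall.

\begin{prop}\label{donsker}
We have $b_n\sim c\,7^nn^{-7}$. If $z$ is the path of a uniform closed walk of length $n$, then $z_n(t)=z(nt)/\sigma\sqrt n$ converges in law to $e$ for the uniform topology.
\end{prop}
\begin{proof}
Consider the Markov chain started at $0$ with transition probabilities $w(\lambda,1,\mu)\dim V_\mu/(7\dim V_\lambda)$. By \cite[\S5]{BBO} it converges to $R$ under the same rescaling. The law of the first $k$ steps of a uniform closed walk has a density with respect to this chain. If the $k$-th position is $\mu$, the density is
\[
\frac{7^kw(\mu,n-k,0)}{b_n\dim V_\mu}
=\frac{\int(\chi/7)^{n-k}\,(\chi_\mu/\dim V_\mu)\,dg}{\int(\chi/7)^n\,dg}.
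\]
The integrals are over the compact group $G_2$, and $\chi,\chi_\mu$ are the characters of $V,V_\mu$.

We have $|\chi|<7$ away from the identity, and $\chi(\exp X)/7=1-\sigma^2|X|^2/2+o(|X|^2)$. The group has dimension $14$, so Laplace's method gives $\int(\chi/7)^n\sim\int|\chi/7|^n\sim cn^{-7}$. Now let $k=\lfloor tn\rfloor$ with $t<1$. It follows that the densities are bounded. Suppose that $\mu/\sigma\sqrt n\to x$, and substitute $g=\exp(X/\sigma\sqrt{n-k})$ in the numerator, so that $X$ is asymptotically a standard Gaussian. By Kirillov's character formula, $\chi_\mu(g)/\dim V_\mu$ tends to the average of $\exp(i\langle x',X\rangle/\sqrt{1-t})$ over the points $x'$ of the coadjoint orbit of $x$. Hence the density tends to \eqref{dens} with $R(t)=x$.

This gives convergence on $[0,t]$ for each $t<1$. Reversing a closed walk and negating its letters reverses its path, and this gives tightness on $[0,1]$.
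\end{proof}

A time $t\in(0,1)$ is a \emph{left end} for the coordinate $e_k$ if $e_k\ge e_k(t)$ on some interval $[t,t+\epsilon]$. It is a \emph{right end} if this holds on some $[t-\epsilon,t]$. It is an \emph{end} if it is either.

\begin{lemma}\label{generic}
The following hold almost surely.
\begin{enumerate}
\item Each $e_k$ is positive on $(0,1)$, and no two of its local minima have the same value.
\item No time is a left end for both coordinates, and no time is a right end for both.
\item The numbers $e_1(t)$, where $t$ is an end for both coordinates, form a null set.
\end{enumerate}
\end{lemma}
\begin{proof}
Positivity is part of the definition of $R$. On compact subintervals of $(0,1)$ the increments of $e$ are absolutely continuous with respect to those of a planar Brownian motion $W$. So it suffices to prove the other statements for $W$. The statement on local minima is standard.

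The chamber lies in a right-angled quadrant. At a right end for both coordinates, two independent Brownian motions would therefore be at their running minima, measured from some earlier rational time. By L\'evy's theorem this has the same probability as a return of planar Brownian motion to its starting point, which is zero. Time reversal deals with left ends. This proves (2).

Fix a level. Almost surely it is not a local minimum value of $W_1$. Then each right end for $W_1$ at this level is the first hitting time of the level after some rational time. Such a time is not a left end for $W_2$, by the strong Markov property, and it is not a right end for $W_2$, by (2). Fubini's theorem gives (3) for the right ends of $W_1$, and time reversal gives it for the left ends.
\end{proof}

\section{Diagrams}\label{diagrams}
\begin{defn}
A \emph{non-positive diagram} with $n$ boundary points is a graph embedded in a disc, up to isotopy. It has $n$ univalent vertices at marked points of the boundary, its other vertices are trivalent, and each internal face has at least six sides.
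\end{defn}

The \emph{dual complex} $M$ has a vertex for each region, an edge of length one for each edge, and an equilateral triangle for each trivalent vertex. It is a contractible planar complex. For $n\ge3$, the duals of connected diagrams are the triangulations of an $n$-gon in which all interior degrees are at least six.

Identify each triangle with a triangle of the weight lattice. The norm $N$ then gives a length metric $d_M$. For the Euclidean norm this metric is CAT(0), by the link condition \cite[II.5]{BH}. For the hexagonal norm it agrees on vertices with the graph distance. Indeed, the graph distance from a fixed vertex, extended affinely over each triangle, is $1$-Lipschitz for this norm.

We need Westbury's bijection in dual form. The path $z$ of a closed walk is a sequence of steps $\pm\omega_1$ and $\pm\omega_2$. Mark the midpoint of each step on the circle $\mathbb R/n\mathbb Z$. For each $k$, match the steps $+\omega_k$ with the steps $-\omega_k$ as brackets, and join matched points by a straight chord of colour $k$. Chords of the same colour do not cross.

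Let $K$ be the complex dual to this chord diagram. It has a vertex for each region, an edge for each segment of a chord, and a quadrilateral for each crossing. Label a region by $h=(h_1,h_2)$, where $h_k$ is the number of chords of colour $k$ separating it from the point $0$ of the circle. Extend affinely to a map $h:K\to C$. This identifies each cell with a segment or a parallelogram with sides $\omega_1,\omega_2$.

The path $z$ lifts to a circuit around $K$. For each letter other than $\pm\omega_1$, glue a triangle to $K$ along the two segments $D$ and $H$ of this circuit. For the letter $(0,0)$ the triangle is equilateral. For the other four letters it is the triangle with vertices $0$, $D$, $H$. In every case the free side has length one.

\begin{theorem}[{Westbury \cite[\S4]{We}}]\label{bij}
The resulting space is the dual complex $M$ of a non-positive diagram. This gives a bijection from closed walks of length $n$ to non-positive diagrams with $n$ boundary points.
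\end{theorem}

Here is the translation from \cite{We}. The chords of colours $1$ and $2$ are the strands of single and double edges running through the diamonds. A parallelogram is dual to the two vertices at which a single strand passes a double strand. The glued triangles are dual to the pictures of the letters. Each edge of length $\sqrt3$ is the common base of two isosceles triangles with apex angle $2\pi/3$. Removing a double edge replaces the long diagonal of this rhombus by the short one, which does not change the space.

\begin{example}
The closed walk through the weights
\[ (0,0),\ (1,0),\ (0,1),\ (2,0),\ (0,1),\ (1,0),\ (0,0) \]
has no crossings. Its four glued triangles form a regular hexagon, so the diagram is a hexagon with six legs. The closed walk through
\[ (0,0),\ (1,0),\ (2,0),\ (1,1),\ (0,1),\ (1,0),\ (0,0) \]
has one crossing, and $M$ is a straight strip of four equilateral triangles.
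\end{example}

\begin{lemma}\label{discrete}
\begin{enumerate}
\item There is a retraction $M\to K$ whose Lipschitz constant and displacement are bounded by an absolute constant.
\item The map $h$ extends to a map $M\to E$ which preserves the $N$-length of every path.
\item Two vertices of $K$ which are separated by $r_k$ chords of colour $k$ are joined in $K$ by a path of length $r_1N(\omega_1)+r_2N(\omega_2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), retract each glued triangle onto its two glued sides. For (2), extend $h$ affinely over the triangles of the non-zero letters. Fold the triangle of a letter $(0,0)$ in half, so that its glued sides coincide, and map the result isometrically. Each piece is then mapped by an isometry which respects the lattice directions, and so respects both norms. For (3), draw a generic straight segment between the two regions. It crosses each separating chord once and crosses no other chord.
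\end{proof}

It follows that the graph distance from the boundary vertex at time $0$ to the boundary vertex at time $i$ is $\|z(i)\|$. Also $M$ has diameter $O(n)$ and has $O(n^2)$ triangles.

\section{Trees}
We now construct $K$ in a way which applies to any continuous path $f:[0,T]\to C$ with $f(0)=f(T)=0$. Put $\Delta=\{(s,t):0\le s\le t\le T\}$ and $m_k(s,t)=\min_{[s,t]}f_k$.

Let $T_k$ be the rooted real tree coded by $f_k$. It is the quotient of $[0,T]$ by the pseudometric $f_k(s)+f_k(t)-2m_k(s,t)$. Let $p_k:[0,T]\to T_k$ be the projection. For $x_k\in T_k$ put $A(x_k)=p_k^{-1}(x_k)$, and let $I(x_k)$ be the smallest interval containing $A(x_k)$. Thus $I(x_k)$ is the set of times which project to descendants of $x_k$. For $x=(x_1,x_2)$ put $J(x)=I(x_1)\cap I(x_2)$, and let $h(x)\in C$ be the pair of heights. Give $T_1\times T_2$ the metric
\[ \delta=N(\omega_1)\,d_{T_1}+N(\omega_2)\,d_{T_2}. \]

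\begin{defn}
Let $\Phi(s,t)\in T_1\times T_2$ be the point whose $k$-th coordinate is the highest common ancestor of $p_k(s)$ and $p_k(t)$. Put $K_f=\Phi(\Delta)$. For $x,x'\in K_f$, let $d_f(x,x')$ be the infimum of the $N$-length of $h\circ\gamma$, over all $\delta$-Lipschitz paths $\gamma$ from $x$ to $x'$ in $K_f$. Let $\vol$ be the image of Lebesgue measure under $t\mapsto\Phi(t,t)$.
\end{defn}

Our limit is $(K_e,d_e,\vol)$. We record three elementary facts.

First, a path in a rooted tree passes through the highest common ancestor of its endpoints. So the distance between the endpoints is at most the variation of the height. In particular $d_f\ge c\delta$.

Second, $h(\Phi(s,t))=(m_1(s,t),m_2(s,t))$, and the distance between the $k$-th coordinates of $\Phi(s,t)$ and $\Phi(s',t')$ is
\begin{equation}\label{treedist}
m_k(s,t)+m_k(s',t')-2m_k\bigl(\min(s,s'),\max(t,t')\bigr).
\end{equation}

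Third,
\begin{equation}\label{fibre}
\Phi(s,t)=x\iff [s,t]\subset J(x)\text{ and }[s,t]\text{ meets both }A(x_1)\text{ and }A(x_2).
\end{equation}
So $x\in K_f$ exactly when $A(x_1)$ meets $I(x_2)$ and $A(x_2)$ meets $I(x_1)$. Regard $\mathbb R/T\mathbb Z$ as the boundary of a round disc. The condition then says that the convex hulls of $A(x_1)$ and $A(x_2)$ meet.

For the path $z$ of a closed walk, $T_k$ is the tree dual to the chords of colour $k$. The chords and regions of one colour are convex. So a cell of $K$ amounts to a chord or region of colour $1$ together with a chord or region of colour $2$ which meets it. Steps of different colours occupy disjoint open time intervals, so this is the same incidence condition as above. Hence $K_z=K$, the two maps $h$ agree, and $d_z$ is the length metric of $K$.

Now let $f=e$. By Lemma \ref{generic}(1), each set $A(x_k)$ has at most three points. Call $x\in K_e$ \emph{interior} if $A(x_1)$ and $A(x_2)$ are disjoint. The other points are those of the form $\Phi(t,t)$.

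\begin{lemma}\label{local}
An interior point $x$ has a neighbourhood in $K_e$ made of $2j$ parallelograms arranged in a cycle, where $j$ is $2$ or $3$. Each is the product of an arc starting at $x_1$ and an arc starting at $x_2$, and $h$ embeds it in $E$. The total angle at $x$ is $(j+4)\pi/3$. We have $j=3$ exactly when $A(x_1)$ and $A(x_2)$ are interlaced triples.
\end{lemma}
\begin{proof}
The gaps of $A(x_k)$ on the circle correspond to the components of $T_k\setminus\{x_k\}$. The gap containing $0$ corresponds to the direction of the root. Call a gap of one set \emph{active} if it contains a point of the other set. The two sets are disjoint and linked. So they form $2j$ alternating blocks around the circle, with $j\in\{2,3\}$, and each set has $j$ active gaps. For an active gap $g$ of $A(x_k)$, choose a point $q\in g$ of the other set. Let the \emph{arm} $L_g$ be a short initial segment of the arc from $x_k$ to $p_k(q)$.

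Let $x'\in K_e$ be close to $x$. By compactness, $A(x_k')$ lies in a small neighbourhood of $A(x_k)$. If $x_k'\ne x_k$ then $A(x'_k)$ lies in a single gap $g$. Since $A(x_1')$ and $A(x_2')$ are linked, $g$ is active and $A(x_k')$ has points near both ends of $g$. Then $x_k'$ separates $x_k$ from $p_k(q)$, so $x_k'\in L_g$.

Conversely, each point of $L_g\setminus\{x_k\}$ has preimages near both ends of $g$ and nowhere else. So $L_g\times L_{g'}$ lies in $K_e$ if the chords spanning $g$ and $g'$ cross, and otherwise it meets $K_e$ only in the two arms. The chord of an active gap cuts off one block. It crosses exactly the two chords which cut off the neighbouring blocks. This gives the cycle of $2j$ parallelograms.

The angle of a parallelogram at $x$ is $5\pi/6$ if exactly one of its arms points towards the root, and is $\pi/6$ otherwise. Since $I(x_1)\ne I(x_2)$, at least one of the two gaps containing $0$ is active. If both are active then their chords cross. In either case exactly two angles equal $5\pi/6$. The total is $5\pi/3+(2j-2)\pi/6=(j+4)\pi/3$.
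\end{proof}

\section{Convergence}
For a non-positive diagram $\Gamma$ and a real number $r>1$, let $M(\Gamma;r)$ be the dual complex with the metric $d_M/\sigma\sqrt r$. Equip it with the multiple of area which gives each equilateral triangle the mass $7\pi/(12\sqrt3\,r\log r)$. Put $B(x)=\sum b_nx^n$ and
\[ \kappa=1+\frac{B'(1/7)}{7B(1/7)}\approx1.06 . \]
We use the Gromov--Hausdorff--Prokhorov topology on compact metric spaces with finite measures \cite{ADH}. Our main theorem is the following.

\begin{theorem}\label{main}
Let $N$ be the Euclidean norm or the hexagonal norm.
\begin{enumerate}
\item If $\Gamma_n$ is a uniform non-positive diagram with $n$ boundary points, then $M(\Gamma_n;n)$ converges in law to $(K_e,d_e,\vol)$.
\item If $\Gamma_n'$ is a uniform connected non-positive diagram with $n$ boundary points, then $M(\Gamma_n';\kappa n)$ converges in law to the same limit.
\end{enumerate}
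In particular, the number of vertices divided by $n\log n$ converges in probability to $12\sqrt3/(7\pi)$ in the first case, and to $\kappa$ times this in the second.
\end{theorem}

This section treats the metrics in (1). The measures are treated in Section \ref{vertices}, and (2) is deduced in Section \ref{triangulations}.

By Theorem \ref{bij}, Proposition \ref{donsker} and Skorokhod's theorem, we may assume that $z_n\to e$ uniformly and that $e$ has the properties in Lemma \ref{generic}. Write $M_n=M(\Gamma_n;n)$. Write $K_n\subset M_n$, $\Phi_n$ and $\delta_n$ for the objects built from $z_n$. Using $\Phi_n$ and $\Phi$, we regard all the metrics as pseudometrics on $\Delta$, with $T=1$.

\begin{prop}\label{conv}
Let $\rho_n$ be either the metric of $M_n$ or the length metric of $K_n$. Then $\rho_n\to d_e$ uniformly on $\Delta\times\Delta$. Moreover $d_e\le\delta$.
\end{prop}
\begin{proof}
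By \eqref{treedist}, $\delta_n\to\delta$ uniformly. By Lemma \ref{discrete}(3), $\rho_n\le\delta_n+o(1)$. So every subsequence has a further subsequence along which $\rho_n$ converges uniformly to a pseudometric $\rho\le\delta$. This descends to $K_e$, and it is enough to show that $\rho=d_e$.

We first show that $\rho\ge d_e$. Fix two points of $\Delta$. Let $\gamma_n$ be a geodesic for $\rho_n$ between their images, parametrised by $[0,1]$ at constant speed. Retract it to $K_n$ by Lemma \ref{discrete}(1), and write the result as $u\mapsto\Phi_n(P_n(u))$, where $P_n(0)$ and $P_n(1)$ are the given points. These paths are uniformly Lipschitz for $\delta_n$. Pass to a subsequence along which $P_n(u)$ has a limit $P(u)$ for every rational $u$. Then $u\mapsto\Phi(P(u))$ extends to a $\delta$-Lipschitz path $\gamma$ in $K_e$, and $h\circ\gamma_n\to h\circ\gamma$ at rational times. By Lemma \ref{discrete}(2), $h\circ\gamma_n$ has the same length as $\gamma_n$. Lower semicontinuity of length gives $d_e\le\rho$.

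For the other inequality, let $\gamma=(\gamma_1,\gamma_2)$ be a $\delta$-Lipschitz path in $K_e$ and put $\eta=h\circ\gamma$. It suffices to show that for almost every $u$,
\begin{equation}\label{speed}
\limsup_{v\to u}\frac{\rho(\gamma(u),\gamma(v))}{|u-v|}\le N(\eta'(u)).
\end{equation}
Indeed, we can then integrate the derivative of the Lipschitz function $u\mapsto\rho(\gamma(0),\gamma(u))$.

Take $u$ to be a Lebesgue point of $\eta'$. Since $\rho\le\delta$, the left side of \eqref{speed} is at most $N(\omega_1)|\eta_1'(u)|+N(\omega_2)|\eta_2'(u)|$. This proves \eqref{speed} if one of the two derivatives is zero.

Suppose that neither is zero, and put $x=\gamma(u)$. Then $\eta_k>\eta_k(u)$ on an interval on one side of $u$. So $x_k$ has a proper descendant, and $A(x_k)$ has at least two points. The derivative of a Lipschitz function vanishes almost everywhere on the preimage of a null set. We may therefore assume that $\eta_k(u)$ is neither zero nor a local minimum value of $e_k$, and that $\eta_1(u)$ is not in the null set of Lemma \ref{generic}(3). Then $A(x_1)=\{s_1,t_1\}$ and $A(x_2)=\{s_2,t_2\}$ are disjoint linked pairs. Say $s_1<s_2<t_1<t_2$, the other case being symmetric.

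Choose $\alpha\in(s_1,s_2)$, $q\in(s_2,t_1)$ and $\beta\in(t_1,t_2)$. The inequalities
\[ m_1(q,\beta)<y_1<m_1(\alpha,q),\qquad m_2(\alpha,q)<y_2<m_2(q,\beta) \]
hold at $y=h(x)$. So they hold on a small ball $U$ about $h(x)$, both for $e$ and for $z_n$ with $n$ large. For $y\in U$, let $\psi(y)$ be the pair of ancestors of $p_1(q)$ and $p_2(q)$ at heights $y_1$ and $y_2$. Define $\psi_n(y)$ in the same way from $z_n$. By the inequalities, $A(\psi(y)_1)$ meets $(q,\beta)\subset I(\psi(y)_2)$, and $A(\psi(y)_2)$ meets $(\alpha,q)\subset I(\psi(y)_1)$. Hence $\psi(U)\subset K_e$, and likewise $\psi_n(U)\subset K_n$. Since $h\circ\psi_n$ is the identity, straight segments give
\[ \rho_n(\psi_n(y),\psi_n(y'))\le N(y-y'). \]
By \eqref{fibre} we can write $\psi(y)=\Phi(s,t)$ with $s\le q\le t$. Both $\Phi_n(s,t)$ and $\psi_n(y)$ are pairs of ancestors of the images of $q$, and their heights tend to $y$. So their $\delta_n$-distance tends to zero. Therefore $\rho(\psi(y),\psi(y'))\le N(y-y')$. By Lemma \ref{local}, $\psi(U)$ is a neighbourhood of $x$. So $\gamma=\psi\circ\eta$ near $u$, and \eqref{speed} follows.
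\end{proof}

Every point of $M_n$ is within $o(1)$ of $K_n$. Hence $M_n\to(K_e,d_e)$ in the Gromov--Hausdorff sense.

\section{The limit}
Put $\ell(y)=y_1+2y_2$. Let $\beta_1,\dots,\beta_5$ be the linear forms $y_2,\ y_1,\ 2y_2,\ y_1,\ y_2$, whose sum is $2\ell$. For a path $f$ and $s\le t$, put
\[ F_f(s,t)=\ell(f(s))+\ell(f(t))-\min_{s\le t_1\le\dots\le t_5\le t}\ \sum_{i=1}^5\beta_i(f(t_i)). \]
This is the analogue for $G_2$ of the pseudometric which defines a real tree.

\begin{theorem}\label{shape}
The following hold almost surely.
\begin{enumerate}
\item The space $(K_e,d_e)$ is homeomorphic to a closed disc. Its boundary is the curve $t\mapsto\Phi(t,t)$, which has Hausdorff dimension two.
\item For the Euclidean norm, $K_e$ is CAT(0). Its interior is flat except at isolated cone points of angle $7\pi/3$. These accumulate at every point of the boundary.
\item For the hexagonal norm, $d_e(\Phi(s,s),\Phi(t,t))=F_e(s,t)$ for all $s\le t$.
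\end{enumerate}
\end{theorem}
\begin{proof}
(1) Since $c\delta\le d_e\le\delta$, the space $K_e$ is the topological quotient of $\Delta$ by the fibres of $\Phi$. Place $\Delta$ in the sphere $\mathbb R^2\cup\{\infty\}$, and let each point outside $\Delta$ be a class by itself. This equivalence relation is closed. By \eqref{fibre}, the fibre over $x$ is star-shaped about the point given by the endpoints of $J(x)$. So every class is connected and has connected complement. By Moore's theorem \cite{Mo}, the quotient is a sphere.

The two sides $s=0$ and $t=1$ of $\Delta$ form one fibre. If $\Phi(s,s)=\Phi(t,t)$ with $0<s<t<1$, then $s$ is a left end for both coordinates, which Lemma \ref{generic}(2) excludes. So the image of $\partial\Delta$ is a Jordan curve. The image of the complement of $\Delta$ is connected, and is both open and closed in the complement of this curve. It is therefore one of the two sides. By the Schoenflies theorem, its complement $K_e$ is a closed disc.

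The curve $t\mapsto\Phi(t,t)$ is H\"older of every exponent less than $1/2$, because $d_e\le\delta$. So its dimension is at most two. The Lipschitz map $h$ sends it onto the range of $e$, which has dimension two.

(2) A Gromov--Hausdorff limit of compact CAT(0) spaces is CAT(0) \cite[II.3.10]{BH}. The local structure is given by Lemma \ref{local}. It remains to find interlaced triples in every time interval. Consider a piecewise linear path whose first coordinate takes the values $0,2,1,2,0$ at the times $0,2,4,6,8$, and whose second takes the same values at the times $1,3,5,7,9$. It has the interlaced triples $\{1,4,7\}$ and $\{2,5,8\}$. Every uniformly close path has interlaced triples near these. So Brownian motion has interlaced triples in a given interval with positive probability. By scaling and independence of increments, it has them in every interval almost surely. The same then holds for $e$.

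(3) We first show that $d_e\ge F_e$. Let $z$ be the path of a closed walk and fix $s$. Put $c_0(q)=0$. For $1\le j\le5$, let $c_j(q)$ be the infimum of $\sum_{i\le j}\beta_i(z(t_i))$ over $s\le t_1\le\dots\le t_j\le q$, which is $+\infty$ if $q<s$. For $x\in K_z$ and $q\in J(x)$, put
\[ G(x)=\ell(z(s))+\ell(h(x))-\min_{0\le j\le5}\Bigl(c_j(q)+\sum_{i>j}\beta_i(h(x))\Bigr). \]
This does not depend on $q$, because $\beta_i\circ z\ge\beta_i(h(x))$ on $J(x)$. On a closed cell of $K_z$ we can use a single $q$, namely one which works at its highest vertex. There $G$ is a maximum of affine functions of $h(x)$, whose linear parts are among
\[ \pm y_2,\qquad\pm(y_1+y_2),\qquad\pm(y_1+2y_2). \]
So $G$ is $1$-Lipschitz for $d_z$. Also $G(\Phi(t,t))=F_z(s,t)$ for $t\ge s$, and this vanishes at $t=s$. Hence $d_z(\Phi(s,s),\Phi(t,t))\ge F_z(s,t)$. Proposition \ref{conv} gives the same inequality for $e$.

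By continuity it is now enough to show that, for fixed $s<t$, both sides have the same law. The uniform diagram is invariant under rotation. So the graph distance between the boundary vertices at times $i<j$ has the law of $\ell(z(j-i))$. In the limit, the left side has the law of $\ell(e(t-s))$.

For the right side we use the Pitman transform $\mathcal P_{w_0}$ of \cite[\S2]{BBO}. It sends a Littelmann path to the dominant path in its component of the crystal. For $G_2$, \cite[Theorem 2.4]{BBO} gives $\ell(\mathcal P_{w_0}f(T))=F_f(0,T)$ whenever $f(0)=0$. The Littelmann path of a word stays within a bounded distance of $z$, and $F_f$ is unchanged by translating $f$. So $F_z(i,j)=\ell(\mu)+O(1)$, where $\mu$ is the highest weight of the component containing the subword in positions $i+1,\dots,j$. The number of closed walks with a given $\mu$ is
\[ w(0,j-i,\mu)\dim\mathrm{Inv}(V^{\otimes i}\otimes V_\mu\otimes V^{\otimes(n-j)})=w(0,j-i,\mu)\,w(\mu,n-j+i,0). \]
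Thus $\mu$ has the law of $z(j-i)$. In the limit, $F_e(s,t)$ also has the law of $\ell(e(t-s))$.
\end{proof}

\section{Vertices}\label{vertices}
The glued triangles have total area $O(n)$. So counting vertices amounts to finding the area of $K$.

\begin{defn}
A \emph{passage} of a path $f$ with apex $y\in E$ is an interval $[s,t]$ such that $f$ lies in the interior of $y+C$ on $(s,t)$, and $f(s)$ and $f(t)$ lie on different open sides of $y+C$.
\end{defn}

Let $z$ be the path of a closed walk, and suppose that neither coordinate of $y$ is an integer. The points $x\in K$ with $h(x)=y$ correspond bijectively to the passages with apex $y$, by $[s,t]=J(x)$ and $x=\Phi(s,t)$. So the area of $K$ is the integral over $y$ of the number of passages.

We sort passages by duration. Put
\[ Y(f;a,L)=\int_E\#\{\text{passages }[s,t]\text{ with apex }y:\ a\le s<a+L,\ L<t-s\le2L\}\,dy . \]
This depends only on the increments of $f$ on $[a,a+3L]$. Passages with the same apex have disjoint interiors, so the integrand is at most one. The apex of $[s,t]$ is $(m_1(s,t),m_2(s,t))$. Hence
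\begin{equation}\label{osc}
Y(f;a,L)\le c\max_{a\le u\le a+3L}|f(u)-f(a)|^2 .
\end{equation}

\begin{lemma}\label{flux}
Let $W$ be standard planar Brownian motion. Then $\EE\,Y(W;0,1)=\frac3\pi\log2$, and $Y(\,\cdot\,;0,1)$ is almost surely continuous at $W$.
\end{lemma}
\begin{proof}
To a passage $[s,t]$ with apex $y$, attach its starting time $s$ and the path $W(s+\cdot)-y$ stopped at time $t-s$. Sum over passages, integrate over $y$, and take the expectation. By stationarity, the resulting measure has the form $ds\otimes\nu$. Area and time scale by the same factor, so $\nu$ is invariant under Brownian scaling.

Let $S$ be the duration of a path and let $r$ be the distance from $0$ to its starting point. By scale invariance,
\[ \nu(1<\sqrt S\le2,\ \lambda<r\le2\lambda)=\nu(1/\lambda<\sqrt S\le2/\lambda,\ 1<r\le2). \]
Integrating against $d\lambda/\lambda$ gives $\nu(1<S\le4)=\nu(1<r\le2)$. Let $\Sigma$ be the segment $1<r\le2$ of one side of $C$, and let $Q$ be the set of paths starting on $\Sigma$. By scale invariance and the symmetry of $C$,
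\[ \EE\,Y(W;0,1)=\nu(1<S\le2)=\nu(Q). \]

Now count the passages in $Q$ which start in $[0,\epsilon)$ and end after $\epsilon$. Substitute $x=W(\epsilon)-y$. The reversed past and the future are independent Brownian motions from $x$. If $\theta(x)$ is the angle from the side containing $\Sigma$, the future leaves $C$ through the other side with probability $6\theta(x)/\pi$. So
\[ \int_Q\min(\epsilon,S)\,d\nu=\int_C\PP_x(\text{leave $C$ through $\Sigma$ by time $\epsilon$})\,\frac{6\theta(x)}\pi\,dx . \]
As $\epsilon\to0$, only points near $\Sigma$ contribute. Writing $v$ for the distance to the side, the right side is asymptotic to
\[ \frac6\pi\int_1^2\frac{dr}r\int_0^\infty v\,\PP(\sqrt\epsilon\,|X|>v)\,dv=\frac{3\epsilon}\pi\log2 , \]
where $X$ is a standard normal variable. Dividing by $\epsilon$ and using monotone convergence gives $\nu(Q)=\frac3\pi\log2$.

For almost every pair $(W,y)$, the path $W$ avoids $y$, no $y_k$ is a local minimum value of $W_k$, and no passage with apex $y$ starts at time $0$ or $1$. Also no such passage has duration $1$ or $2$, since $S$ has no atoms under $\nu$, by scale invariance. Under these conditions the integrand is constant on a uniform neighbourhood of $W$. Continuity follows by dominated convergence.
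\end{proof}

\begin{prop}\label{area}
Take a uniform closed walk of length $n$, and fix $u\in(0,1]$. The passages starting before time $un$ contribute the area $(\frac{9u}{7\pi}+o(1))\,n\log n$, in probability. The passages of duration more than $2n/\sqrt{\log n}$ contribute $o(n\log n)$, in probability.
\end{prop}
\begin{proof}
Passages of duration at most one contribute $O(n)$. Let $L$ run over $1,2,4,\dots$.

First let $z$ be the path of an infinite word of independent uniform letters. By \eqref{osc} and Hoeffding's maximal inequality, the variables $Y(z;0,L)/L$ have uniformly exponential tails. So Donsker's theorem and Lemma \ref{flux} give
\begin{equation}\label{mean}
\frac{\EE\,Y(z;0,L)}L\longrightarrow\sigma^2\,\frac3\pi\log2=\frac9{7\pi}\log2 .
\end{equation}
The variables $Y(z;iL,L)$, with $i$ in a fixed class modulo $3$, are independent and identically distributed. Let $k$ be $\lfloor un/L\rfloor$ or $\lceil un/L\rceil$. By Bernstein's inequality, outside an event of probability $O(n^{-9})$,
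\[ \Bigl|\sum_{0\le i<k}Y(z;iL,L)-\frac{un}L\,\EE\,Y(z;0,L)\Bigr|\le c\bigl(\sqrt{nL\log n}+L\log n\bigr). \]
Sum over $L\le n/\sqrt{\log n}$. The errors add up to $O(n\sqrt{\log n})$. There are $(1+o(1))\log_2n$ values of $L$, so by \eqref{mean} the main terms add up to $(\frac{9u}{7\pi}+o(1))\,n\log n$.

Now condition on the first $n$ letters forming a closed walk. This event has probability at least $cn^{-7}$, so the estimates still hold with probability tending to one. Since $z(n)=0$, for almost every apex the passages starting before time $n$ also end before time $n$. So they are the passages of the closed walk.

It remains to bound the terms with $n/\sqrt{\log n}<L\le n$. There are $O(\sqrt{\log n})$ pairs $(i,L)$ with $L$ in this range and $iL<n$. By \eqref{osc}, applied to the closed walk, each contributes at most $c\max_{[0,n]}|z|^2$. This is $O(n)$ in probability, by Proposition \ref{donsker}.
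\end{proof}

An equilateral triangle has area $\sqrt3/4$, and $\frac9{7\pi}\cdot\frac4{\sqrt3}=\frac{12\sqrt3}{7\pi}$. Up to a part of mass $o(1)$, the measure on $M_n$ is the image under $\Phi_n$ of a measure on $\Delta$, given by the points $(s/n,t/n)$ for passages $[s,t]$. By Proposition \ref{area}, this measure converges in probability to the uniform probability measure on the diagonal. Together with Proposition \ref{conv}, this proves Theorem \ref{main}(1).

\section{Triangulations}\label{triangulations}
We now prove Theorem \ref{main}(2). Let $a_m$ be the number of connected non-positive diagrams with $m$ boundary points, with $a_0=1$. Decomposing a diagram into components gives Kuperberg's identity $B(x)=\sum a_m(xB(x))^m$. Scherer \cite{Sc} proved that
\begin{equation}\label{scherer}
a_m\sim c\,\tau^{-m}m^{-7},\qquad\text{where }\tau=B(1/7)/7=1/6.82\ldots
\end{equation}

Let $\Psi$ be a bounded Lipschitz function on metric measure spaces which vanishes when the diameter or the total mass is large. Such functions determine convergence in law to a given limit. Multiplying the metric and the measure by $1+o(1)$ changes $\Psi$ by $o(1)$, uniformly. Put
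\[ \phi(m)=\EE\,\Psi(M(\Gamma_m';\kappa m))-\EE\,\Psi(K_e,d_e,\vol). \]
We must show that $\phi(m)\to0$. The first lemma shows this on average.

\begin{lemma}\label{giant}
Let $X_n$ be the largest number of boundary points of a component of $\Gamma_n$. Then $(X_n-n/\kappa)/\sqrt n$ converges in law to a non-degenerate centred Gaussian, and $\EE\,\phi(X_n)\to0$.
\end{lemma}
\begin{proof}
The decomposition into components identifies their sizes with the non-zero outdegrees of a simply generated tree with $n+1$ vertices and weights $a_m$. The probability distribution proportional to $a_m\tau^m$ is asymptotic to $cm^{-7}$. Differentiating Kuperberg's identity shows that its mean is $1-1/\kappa$. For such a power law with mean less than one, the condensation theorem \cite[Theorem 19.34]{Ja} says that the largest outdegree divided by $n$ converges in probability to one minus the mean. So $X_n/n\to1/\kappa$.

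Let $\xi_i$ be independent, with $\PP(\xi_i=k+1)=b_k7^{-k}/B(1/7)$, and put $S_m=\xi_1+\dots+\xi_m$. These variables have mean $\kappa$, span one, and tails $O(k^{-6})$. For $m>n/2$, a diagram with $X_n=m$ consists of a connected diagram with an arbitrary diagram in each of its $m$ gaps. Allowing for the base point,
\[ \PP(X_n=m)=\frac nm\,\frac{a_m\tau^m}{b_n7^{-n}}\,\PP(S_m=n). \]
The coefficient of $\PP(S_m=n)$ tends to a positive constant as $m/n\to1/\kappa$. The events $\{S_m=n\}$ are disjoint. By the central limit theorem, those with $|m-n/\kappa|>a\sqrt n$ have small total probability when $a$ is large. The local limit theorem now gives the Gaussian limit.

Given $X_n=m$, the large component is uniform up to rotation. The numbers of boundary points in its gaps are the $\xi_i-1$, conditioned on $S_m=n$. For $m=n/\kappa+O(\sqrt n)$, this condition has probability at least $c/\sqrt n$. Without it, each of the events $\max\xi_i>n^{1/3}$ and $\sum\xi_i^2>2n\,\EE\xi_1^2$ has probability $O(1/n)$. So, with probability tending to one, the duals of the diagrams in the gaps have diameters $O(n^{1/3})$ and have $O(n)$ triangles in all. Each is attached to the dual of the large component at one vertex. Removing them therefore does not affect the limit in Theorem \ref{main}(1).
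\end{proof}

\begin{lemma}\label{slow}
If $m\to\infty$ and $m'-m=o(\sqrt m)$, then $\phi(m')-\phi(m)\to0$.
\end{lemma}
\begin{proof}
Regard $\Gamma_m'$ as a triangulation of an $m$-gon. At most $4^m$ triangulations have no interior vertex, and by \eqref{scherer} we may ignore them. From any other triangulation, repeatedly remove triangles which have two sides on the boundary. The result does not depend on the order, and we call it the \emph{kernel}. The triangulation is recovered by attaching to each side of the kernel an arbitrary, possibly trivial, triangulated polygon without interior vertices.

Let $\zeta_i\ge1$ be independent, with $\PP(\zeta_i=k)$ proportional to $\mathrm{Cat}_{k-1}\tau^k$, where $\mathrm{Cat}$ denotes the Catalan numbers. These variables have span one, and they have exponential tails because $\tau<1/4$. Let $\kappa'$ be their mean and put $Z_j=\zeta_1+\dots+\zeta_j$. Counting as before, the probability that the kernel has $j$ sides is
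\[ P_m(j)=\frac{u_j\,\PP(Z_j=m)}{a_m\tau^m/m}, \]
where $u_j\ge0$ does not depend on $m$. The denominator is asymptotic to $cm^{-8}$.

We claim that $(j-m/\kappa')/\sqrt m$ is tight under $P_m$. Since $\sum_jP_l(j)\le1$, the local limit theorem gives
\[ \sum_{|j-l/\kappa'|\le\sqrt l}u_j\le c\,l^{-8}\sqrt l \]
for all large $l$. In particular the $u_j$ are bounded, so the terms with $j<m/(2\kappa')$ are exponentially small. For $m/(2\kappa')\le j\le m$, we use the non-uniform local limit theorem \cite[Chapter VII]{Pe}, which gives
\[ \PP(Z_j=m)\le c\,j^{-1/2}\bigl(1+(m-\kappa'j)^2/j\bigr)^{-1}. \]
Summing over windows of length $\sqrt m$ shows that $P_m(|j-m/\kappa'|>a\sqrt m)\le c/a+o(1)$. This proves the claim.

For $j=m/\kappa'+O(\sqrt m)$, the local limit theorem gives $P_{m'}(j)=(1+o(1))P_m(j)$. Given $j$, the kernel is uniform up to rotation. So the two kernels can be coupled to be equal with probability tending to one. For such $j$, the condition $Z_j=m$ has probability at least $c/\sqrt m$. Hence the attached polygons all have size $O(\log m)$ with probability tending to one. They contain at most $m$ triangles in all. They do not alter distances in the kernel, since each folds onto a single triangle. The same holds for $m'$, so the two values of $\Psi$ differ by $o(1)$ in probability.
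\end{proof}

Suppose that $\phi(m_i)$ stays away from zero along some sequence $m_i\to\infty$. By Lemma \ref{slow}, a subsequence of the functions $x\mapsto\phi(\lfloor m_i+x\sqrt{m_i}\rfloor)$ converges locally uniformly to a bounded continuous function $g$, with $g(0)\ne0$. Apply Lemma \ref{giant} with $n=\lfloor\kappa(m_i+x\sqrt{m_i})\rfloor$. It shows that the convolution of $g$ with a fixed Gaussian density vanishes at every $x$. The Fourier transform of a Gaussian has no zeros, so $g=0$ by Wiener's theorem. This contradiction completes the proof of Theorem \ref{main}.

\section{Type $A_2$}
The diagrams of \cite{KK} for the $n$-th tensor power of the vector representation of $SL_3$ are the non-positive diagrams in which every vertex is a source or a sink and every boundary point is a source. They exist when $3$ divides $n$.

Now take $\omega_1,\omega_2$ to be unit vectors at an angle $\pi/3$. The hexagonal norm becomes $\max(|y_1|,|y_2|,|y_1+y_2|)$. Let $e$ be the Brownian excursion in this chamber, defined by \eqref{dens} with $4$ in place of $7$.

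\begin{theorem}
Take a uniform such diagram with $n$ boundary points. Divide distances in the dual complex by $\sqrt{n/2}$, and give each triangle the mass $\pi/(\sqrt3\,n\log n)$. As $n\to\infty$ through multiples of three, this space converges in law to $(K_e,d_e,\vol)$, for either norm. Parts (1) and (2) of Theorem \ref{shape} hold, with cone angle $8\pi/3$.
\end{theorem}
\begin{proof}
There are three letters, with $(D,H)$ equal to $(0,\omega_1)$, $(\omega_1,\omega_2)$ and $(\omega_2,0)$. So $\sigma^2=1/2$. The bijection of \cite{KK}, in the form given in \cite{Ty}, is the construction of Section \ref{diagrams}, with an equilateral triangle glued at each occurrence of the second letter.

In Proposition \ref{donsker} the group now has dimension $8$. Its three central elements contribute equally to each integral. Reversing a walk also exchanges the two coordinates. With these changes the proof is the same.

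The remaining arguments use the angle $\vartheta$ of the chamber in three places. Lemma \ref{generic} needs $\vartheta\le\pi/2$. The total angle in Lemma \ref{local} is $2(\pi-\vartheta)+(2j-2)\vartheta$, which is now $2\pi$ or $8\pi/3$. The constant in Lemma \ref{flux} is $(\log2)/(2\vartheta)$, so the area is asymptotic to $\frac{\sigma^2}{2\vartheta}n\log n=\frac3{4\pi}n\log n$. This corresponds to $\frac{\sqrt3}\pi n\log n$ triangles.
\end{proof}

\end{document}
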